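\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ex}{\mathcal{E}_x}
\newcommand{\Ez}{\mathcal{E}_z}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\UH}{\mathrm{H}}

\begin{document}
\title{Bayes-Optimal Phase Retrieval from Coded Diffraction Patterns:\\ The Replica Formula at Every Noise Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the recovery of a complex signal from a fixed number $\delta$ of noisy coded diffraction patterns, that is, Fourier magnitudes recorded behind random phase masks. We prove that the mutual information per pixel converges to the formula that the replica method predicts for Haar matrices. The result covers circularly symmetric i.i.d.\ priors, including sparse ones, and holds at every noise level, whatever the number of fixed points of the replica equations. It yields the exact minimum mean square error once the global phase is fixed by a vanishing amount of side information. Two consequences for Gaussian signals are: (i) With two masks and any amount of noise, every estimator is asymptotically orthogonal to the signal. (ii) With $\delta\ge3$ masks, the optimal noise sensitivity is $\frac{4(\delta-1)}{\delta(\delta-2)}$. The main step shows that the cavity fields of the posterior are Gaussian. It uses the global phase symmetry of the problem in place of rotational invariance of the matrix.
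\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Notations}
We identify $\C$ with $\R^2$ when we take derivatives. For vectors and tensors, $|\cdot|$ is the Euclidean (Frobenius) norm, and $\|\cdot\|$ is the operator norm. The circularly symmetric Gaussian law of variance $v$ is $\mathcal{CN}(0,v)$, and $\Phi$ is the standard normal distribution function. Information is measured in nats, and $\mmse(U\mid Y)=\E|U-\E[U\mid Y]|^2$. Constants $c,C$ do not depend on the dimension.

\subsection{Informal statement of our results}
In coded diffraction imaging \cite{CLS}, a signal $\bm x\in\C^n$ is multiplied by $\delta$ known masks, and a detector records noisy versions of the $m=\delta n$ magnitudes $|z_a|$, where
\begin{equation}\label{eq:cdp}
\bm z=\bm{Ax},\qquad \bm A=\begin{bmatrix}\bm F\bm D_1\\ \vdots\\ \bm F\bm D_\delta\end{bmatrix}.
\end{equation}
Here $\bm F$ is the unitary Fourier matrix and the $\bm D_l$ are diagonal.

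Ma, Xu and Maleki \cite{MXM} pointed out that guarantees with unspecified constants cannot tell a user how many measurements to take or how much noise will cost. They gave exact answers for a message passing algorithm, AMP.A, when $\bm A$ has i.i.d.\ Gaussian entries. For the physically realizable matrix \eqref{eq:cdp}, three questions come before any choice of algorithm.
\begin{enumerate}
\item[Q.1] How much information do $\delta$ noisy patterns carry, and what is the smallest achievable error?
\item[Q.2] How many masks are needed when there is noise?
\item[Q.3] Theory usually replaces \eqref{eq:cdp} by a matrix with Haar-distributed orthogonal columns \cite{DMM,MLKZ}. Are the resulting predictions correct for the optimal estimator?
\end{enumerate}

\noindent\textbf{Informal result 1.} For every $\delta$, every circularly symmetric prior and every noise level, the mutual information per pixel converges to the infimum of an explicit function of one variable. This is the replica prediction for the Haar model. For $\delta\ge2$, the minimizer determines the minimum mean square error (MMSE).\medskip

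\noindent\textbf{Informal result 2.} For a Gaussian signal and two masks, no estimator is correlated with the signal, however small the noise is.\medskip

\noindent\textbf{Informal result 3.} For a Gaussian signal, $\delta\ge3$ masks and amplitude noise of small variance $\sigma^2$, the MMSE is approximately $\frac{4(\delta-1)}{\delta(\delta-2)}\sigma^2$. For comparison, the noise sensitivity of AMP.A with a Gaussian matrix is $\frac4{\delta-2}$ \cite{MXM}.\medskip

Magnitudes say nothing about the global phase of $\bm x$. As in \cite{MLKZ}, we therefore define the MMSE with a side observation whose strength tends to zero after $n\to\infty$. Our proof that this error is attained uses the side observation. The formula for the mutual information, the lower bound on the error and Informal result 2 hold without it. We make no claim about efficient algorithms, exactly noiseless data, or real-valued signals.

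\subsection{Related work}
\subsubsection{Existing work on structured matrices}
Cand\`es, Li and Soltanolkotabi \cite{CLS} proved that PhaseLift succeeds with polylogarithmically many masks. Recent refinements include \cite{HL,CJWX}. These are order-wise guarantees, and they do not give the optimal error for a fixed number of masks.

Sharp universality results for structured matrices are known for a bounded number of message passing iterations \cite{DB,DLS,WZF}. They do not determine the Bayes error, since message passing need not compute the posterior mean when its state evolution has several fixed points. For linear measurements, Tulino, Caire, Verd\'u and Shamai \cite{TCVS} conjectured that the Haar replica formula also applies to the Fourier matrix.

\subsubsection{Fundamental limits}
For i.i.d.\ matrices, the replica formula was proved in \cite{RP} for linear measurements and in \cite{BKMMZ} for nonlinear ones. The weak recovery threshold of phase retrieval was found in \cite{MM}. For rotationally invariant matrices the formula goes back to Kabashima \cite{Kab}, and the linear case was proved under a high-temperature condition in \cite{LFSW}.

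Two papers are closest to ours. Maillard, Loureiro, Krzakala and Zdeborov\'a \cite{MLKZ} state the complex formula as their Conjecture 2.1, and prove it for certain matrices that have an i.i.d.\ Gaussian factor. Dudeja, Ma and Maleki \cite{DMM} show that weak recovery is impossible in the Haar model when $\delta<2$. They introduce that model as a proxy for \eqref{eq:cdp}. To our knowledge, no exact information-theoretic formula was known for phase retrieval with the matrix \eqref{eq:cdp} and $\delta\ge2$.

\subsubsection{Tools}
The decomposition of Gaussian polynomials into asymptotically Gaussian pieces is due to De and Servedio \cite{DS} and to Herry, Malicet and Poly \cite{HMP}; see also \cite{Jones,Assaad}. We include a proof of the version we need. We also use a variance bound in the style of Chatterjee \cite{Cha}, the Wasserstein continuity of entropy \cite{PW}, and Mourrat's Hamilton--Jacobi viewpoint \cite{Mou}. The heuristic that one nonlinear channel looks like Gaussian noise to the others is developed in \cite{Ree}. The new ingredient is Proposition \ref{prop:cavity}, which proves such a statement with the matrix held fixed.

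\subsection{Organization of the paper}
Section \ref{sec:results} defines the model and states the theorems. Section \ref{sec:proofs} collects background material and then proves the theorems in order.

\section{Asymptotic analysis of the Bayes-optimal estimator}\label{sec:results}

\subsection{Asymptotic framework and the replica potential}
\begin{definition}\label{def:model}
Fix an integer $\delta\ge1$ and let $n\to\infty$. The signal, the masks and the noise variables below are independent.
\begin{itemize}
\item[--] $\bm F$ is the unitary Fourier matrix of an abelian group of order $n$. This includes images of any dimension.
\item[--] The diagonal entries of the $\bm D_l$ are i.i.d., uniform on the unit circle or on the $q$-th roots of unity for a fixed $q\ge2$.
\item[--] The entries of $\bm x$ are i.i.d.\ with a circularly symmetric law $p_X$ that has unit variance and finite moments of all orders.
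\item[--] The measurements are
\[
y_a=f(|z_a|,\theta_a)+w_a,\qquad \theta_a,w_a\sim\mathcal N(0,1),
\]
where $f:\R_+\times\R\to\R$ is almost everywhere continuous and of polynomial growth.
\item[--] The side observation of strength $t\ge0$ is $\bm y^t=\sqrt t\,\bm x+\mathcal{CN}(0,\bm I)$. It is uninformative when $t=0$.
\end{itemize}
\end{definition}
Noisy amplitudes correspond to $f(r,\theta)=r/\sigma$, and noisy intensities to $f(r,\theta)=r^2/\sigma$. The unobserved variable $\theta$ allows further randomness, such as Poisson photon counts. The matrix is always known to the estimator. Write $I_n(t)=\frac1nI(\bm x;\bm y,\bm y^t)$, which is a function of the masks, and let $\mathrm{MMSE}_n(t)$ be the average over the masks of $\frac1n\mmse(\bm x\mid\bm y,\bm y^t)$.

\begin{definition}\label{def:pot}
Let $X\sim p_X$ and $N\sim\mathcal{CN}(0,1)$ be independent, and set
\[
\iota(\gamma)=I(X;\sqrt\gamma X+N),\qquad \Ex(\gamma)=\mmse(X\mid\sqrt\gamma X+N).
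\]
For $v\in[0,1]$, let $Z=\Omega+\sqrt vN$ with an independent $\Omega\sim\mathcal{CN}(0,1-v)$. Let $y=f(|Z|,\theta)+w$, and set
\[
\Psi(v)=I(Z;y\mid\Omega),\qquad \Ez(v)=\mmse(Z\mid\Omega,y).
\]
For $\lambda\ge0$ the replica potential is
\begin{equation}\label{eq:pot}
P_t(\lambda)=\iota(t+\delta\lambda)+\delta\Big[\Psi(v_t(\lambda))-\log\big(1+\lambda v_t(\lambda)\big)\Big],
\qquad \frac1{v_t(\lambda)}=\frac1{\Ex(t+\delta\lambda)}-\lambda .
\end{equation}
\end{definition}
Since $\Ex(\gamma)\le1/(1+\gamma)$, we have $v_t(\lambda)\in(0,1]$. The function $P_t$ is a one-variable form of the potential of \cite{MLKZ} for a matrix with orthogonal columns. For $\delta\ge2$ its stationary points solve $\Ez(v_t(\lambda))=\Ex(t+\delta\lambda)$, which is the fixed point equation of Bayesian vector AMP \cite{SRF}.

\subsection{Mutual information and optimal error}
\begin{theorem}[replica formula]\label{thm:main}
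For every $\delta\ge1$ and $t\ge0$,
\[
I_n(t)\longrightarrow\mathcal I(t):=\inf_{\lambda\ge0}P_t(\lambda)
\]
in probability and in $L^1$.
\end{theorem}

\begin{theorem}[optimal error]\label{thm:mmse}
Let $\delta\ge2$. Then $P_t$ has a largest minimizer $\lambda_t$. Put $\varepsilon_t=\Ex(t+\delta\lambda_t)$.
\begin{enumerate}
\item[(i)] If $t>0$ and the minimizer is unique, then $\mathrm{MMSE}_n(t)\to\varepsilon_t$. Uniqueness holds for all but countably many $t$.
\item[(ii)] $\lim_{t\downarrow0}\liminf_n\mathrm{MMSE}_n(t)=\lim_{t\downarrow0}\limsup_n\mathrm{MMSE}_n(t)=\varepsilon_0$.
\item[(iii)] Every unit-norm estimator $\hat{\bm x}(\bm y,\bm A)$ satisfies $\limsup_n\frac1n\E|\hat{\bm x}^\UH\bm x|^2\le1-\varepsilon_0$.
\end{enumerate}
\end{theorem}

\subsection{The number of masks and noise sensitivity}
\begin{theorem}[two masks]\label{thm:two}
Let $p_X=\mathcal{CN}(0,1)$ and $\delta=2$. For every $f$ we have $\varepsilon_0=1$. Hence $\frac1n\E|\hat{\bm x}^\UH\bm x|^2\to0$ for every unit-norm estimator $\hat{\bm x}(\bm y,\bm A)$.
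\end{theorem}

\begin{theorem}[noise sensitivity]\label{thm:noise}
Let $p_X=\mathcal{CN}(0,1)$, $\delta\ge3$ and $f(r,\theta)=r/\sigma$. Then
\[
\lim_{\sigma\to0}\frac{\varepsilon_0}{\sigma^2}=\frac{4(\delta-1)}{\delta(\delta-2)}.
\]
\end{theorem}

\section{Proofs of our main results}\label{sec:proofs}

\subsection{Background on Gaussian channels}
We use the following standard facts \cite{GSV,PP}. Let $Y=S_p+\sigma w$, where $w$ is an independent standard Gaussian vector and $S_p$ depends smoothly on a parameter $p$. Then
\begin{equation}\label{eq:immse}
\partial_pI(S_p;Y)=\sigma^{-2}\,\E\big\langle S_p-\E[S_p\mid Y],\,\partial_pS_p\big\rangle .
\end{equation}
Suppose next that a complex vector $U$ is observed through $\sqrt\gamma U+\mathcal{CN}(0,\bm I)$ along with other data, and let $\bm C$ be its posterior covariance. Then
\begin{equation}\label{eq:second}
\partial_\gamma I=\E\operatorname{tr}\bm C,\qquad -\partial_\gamma\E\operatorname{tr}\bm C\ge\E|\bm C|^2 .
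\end{equation}
In particular, $I$ is concave in $\gamma$, and $\partial_\gamma(1/\mmse)\ge1$ for scalar $U$.

\begin{lemma}\label{lem:cont}
Let $S,S'$ be random vectors in $\R^N$ and $d=\E|S-S'|^2$. Then
$|I(S;S+w)-I(S';S'+w)|\le C(\sqrt{Nd}+d)$ with an absolute constant $C$.
\end{lemma}
\begin{proof}
Write $S+w=(S'+\sqrt{1-\eta}\,w_1)+(S-S'+\sqrt\eta\,w_2)$ and reveal the two summands separately. This gives
\[
I(S;S+w)\le I(S';S'+w)-\tfrac N2\log(1-\eta)+\tfrac d{2\eta}.
\]
Take $\eta=\min(\frac12,\sqrt{d/N})$, and then exchange $S$ and $S'$.
\end{proof}

\begin{lemma}\label{lem:pot}
For $v\in(0,1]$ let $\ell(v)=1/\Ez(v)-1/v$.
\begin{enumerate}
\item[(i)] $\ell$ is continuous, nonnegative and nonincreasing, and $\Psi'(v)=\ell(v)/(1+v\ell(v))$. If $f$ is Lipschitz, then $\ell$ is bounded.
\item[(ii)] Write $v=v_t(\lambda)$ and $\Delta=\Psi'(v)-\lambda/(1+\lambda v)$. Then $\Delta$ has the sign of $\ell(v)-\lambda$, and
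\[
\partial_\lambda(1/v)\ge\delta-1,\qquad \partial_\lambda P_t=\delta\Delta\,\partial_\lambda v,\qquad \partial_tP_t=\Ex(t+\delta\lambda)+\delta\Delta\,\partial_tv .
\]
\item[(iii)] If $\sup\ell<\Lambda$, then $P_t$ has a minimizer $\lambda_*\in[0,\Lambda]$ such that $v_t(\lambda_*)$ maximizes $\Psi(v)-\log(1+\lambda_*v)$ over $[0,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The variable $\Omega$ is a Gaussian observation of $Z$ of strength $\gamma=1/v-1$, and $\Psi=I(Z;\Omega,y)-I(Z;\Omega)$. So \eqref{eq:second} gives $\Psi'=(v-\Ez)/v^2$ and the monotonicity of $\ell$. The van Trees inequality gives $\ell\le\mathrm{Lip}(f)^2/2$. Part (ii) follows from \eqref{eq:second} and the identity $v/(1+\lambda v)=\Ex(t+\delta\lambda)$.

For (iii), the function $\ell(v_t(\lambda))-\lambda$ is nonnegative at $0$ and negative on $[\Lambda,\infty)$. By (ii), we can move from any $\lambda$ to a zero of this function without increasing $P_t$. Thus some zero $\lambda_*$ is a minimizer. The derivative of $\Psi(v)-\log(1+\lambda_*v)$ has the sign of $\ell(v)-\lambda_*$, which is nonincreasing and vanishes at $v_t(\lambda_*)$.
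\end{proof}

\subsection{Background on limits of Gaussian polynomials}\label{sec:chaos}
Fix a free ultrafilter on the integers. In this section and in Sections \ref{sec:obs}--\ref{sec:cavity}, all limits in $n$ are taken along it. On the ultraproduct probability space \cite{Loeb}, every tight sequence $F_n$ defines a random variable $[F_n]$. The joint law of finitely many such variables is the limit of the joint laws. This device lets all the variables we need converge at once.

Let the $n$-th probability space be a Euclidean space $H$ with its standard Gaussian measure. We write $I_d(T)$ for the multiple Wiener integral of the symmetrization of a $d$-tensor $T$, and we use hypercontractivity and the product formula \cite{NP}. If $T$ has more than $j$ slots, then $I_j(T)$ is the tensor obtained by integrating the first $j$ slots.

A sequence $F_n$ is \emph{smooth} if $\sup_n\E|\nabla^kF_n|^p<\infty$ for all $k\ge0$ and $p\ge1$. A bounded sequence of $d$-tensors is \emph{flat} if, for every splitting of the slots into two nonempty groups, the resulting matrices have operator norm $o(1)$. For $d=1$ this is no restriction. If $T$ is flat, we call $I_d(T)$ a \emph{primitive sequence} of degree $d$, and its limit a \emph{primitive}. Let $\G$ be the closed span of the primitives.

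\begin{lemma}\label{lem:chaos}
\begin{enumerate}
\item[(i)] $\G$ is a Gaussian Hilbert space. We denote its Malliavin derivatives by $\nabla$ and $\partial_e$, $e\in\G$. We let $\mathsf N$ be the operator that multiplies a Wick product of primitives by the sum of their degrees.
\item[(ii)] Polynomials in primitive sequences are dense among smooth sequences for each seminorm $\lim_n(\sum_{r\le k}\E|\nabla^rF_n|^2)^{1/2}$.
\item[(iii)] If $F_n$ is smooth, then $F=[F_n]$ is $\sigma(\G)$-measurable, $\mathsf NF\in L^2$, and $\E|\nabla F|^2\le\lim\E|\nabla F_n|^2$.
\item[(iv)] Let $T$ be flat with $d=j+k$ slots, $k\ge1$, and let $e=[I_d(T)]$. For smooth $F_n$,
\[
\partial_eF=\big[\langle I_j(T),\nabla^kF_n\rangle\big].
\]
\item[(v)] A primitive sequence $\zeta_n$ satisfies $\E\|\nabla^2\zeta_n\|^4\to0$. If its covariances with the coordinates in a set $B_n$ tend to zero uniformly, then $\E\max_{i\in B_n}|\partial_i\zeta_n|^4\to0$.
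\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_n$ be a polynomial of bounded degree and norm. The product formula expands $\langle I_j(T),\nabla^kF_n\rangle$ into integrals of contractions of $T$ with the kernels of $F_n$ over $k+r$ slots, $0\le r\le j$. By flatness, the terms with $r<j$ are $o(1)$ in $L^2$. What remains is
\[
\langle I_j(T),\nabla^kF_n\rangle=\langle T,\nabla^dF_n\rangle+o(1).
\]
The case $k=1$ shows that $\langle T,\nabla^d\,\cdot\rangle$ obeys the Leibniz rule up to $o(1)$. It maps a primitive sequence $\zeta_n$ to $\E[I_d(T)\zeta_n]+o(1)$; when $\zeta_n$ has degree above $d$, this uses the flatness of its kernel. Since $\E[I_d(T)F_n]=\E\langle T,\nabla^dF_n\rangle$, the joint moments of primitives satisfy Wick's recursion. This proves (i), and it proves (iv) for polynomials in primitive sequences.

In the Hilbert space ultraproduct of symmetric $d$-tensors, an element orthogonal to all symmetrized products $T'\otimes T''$ of tensors of positive order is flat. Also, $I_d(T'\otimes T'')$ is a product of two Wiener integrals plus a polynomial of lower degree. By induction on $p$, every sequence of polynomials of degree $p$ and bounded norm is approximated by polynomials in primitive sequences of total degree at most $p$. A smooth sequence is approximated by its chaos truncations, so (ii) follows.

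The same argument shows that the component of $F$ on $\{\mathsf N>p\}$ has norm at most the limit of the norm of the component of $F_n$ in chaoses above $p$. Summing the squares over $p\ge0$ with weights $1$ and $2p+1$ gives (iii). Now (iv) extends to smooth sequences by (ii), (iii) and the Cauchy--Schwarz inequality.

For (v), we have $\|\nabla^2\zeta_n\|^4\le|(\nabla^2\zeta_n)^2|^2$. The product formula expresses $(\nabla^2\zeta_n)^2$ through contractions of the kernel with itself over $1,\dots,d-1$ slots, and these vanish. Finally, hypercontractivity gives
\[
\sum_{i\in B_n}\E|\partial_i\zeta_n|^4\le C\max_{i\in B_n}\E|\partial_i\zeta_n|^2 .
\]
The maximum vanishes by flatness if $d\ge2$, and by assumption if $d=1$.
\end{proof}
The space $\G$ is not separable, but each $\sigma(\G)$-measurable variable depends on countably many coordinates. All sums below therefore have countably many nonzero terms.

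\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection{Roadmap of the proof}
We will interpolate between linear Gaussian measurements of $\bm z$, whose information is explicit, and the phaseless ones. Along the way we need the posterior law of a single $z_a$. We determine it in the following class of models.

\begin{definition}\label{def:reg}
A regular model has $n$ pixel sites $j$ and $m$ detector sites $a$. The letter $b$ stands for a site of either kind. Let $\xi$ collect independent standard Gaussian vectors $\xi_j\in\R^2=\C$ and $\theta_a\in\R^2$. Put $x_j=\varphi(\xi_j)$, $\bm z=\bm{Ax}$, $X_j=\xi_j$ and $X_a=(z_a,\theta_a)$. The observation $Y$ consists of
\[
Y_b=\mu_b(X_b)+\sigma w_b,\qquad \mu_j(\xi_j)=\big(\tau\xi_j,\sqrt{2t}\,x_j\big),\qquad \mu_a(z,\theta)=\mu(z,\theta)=\big(\tau\theta,g(z,\theta)\big),
\]
with standard real Gaussian vectors $w_b$. Here $t,\tau>0$ and $\E|x_j|^2=1$. The maps $\varphi$ and $g$ are smooth, with bounded derivatives of every positive order. Moreover $\varphi(e^{\ii\alpha}\xi_j)=e^{\ii\alpha}\varphi(\xi_j)$, and under $z\mapsto e^{\ii\alpha}z$ each component of $g$ is either real and unchanged, or complex and multiplied by $e^{\ii\alpha}$.
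\end{definition}

For given masks, let $\bm\Sigma$ be the expected posterior covariance matrix of $\bm z$. Let $W$ be a standard Gaussian vector independent of everything else.

\begin{proposition}[Gaussian cavity field]\label{prop:cavity}
Consider a regular model with deterministic masks, noise levels $\sigma_n^2\in[1,2]$ and detectors $a=a_n$. Let $U=(z_a,\mu(X_a))$. Assume that
\begin{enumerate}
\item[(A)] the off-diagonal entries of $\bm{AA}^\UH$ tend to zero uniformly;
\item[(B)] the off-diagonal entries of $\bm\Sigma$ tend to zero uniformly;
\item[(C)] $\mmse(U\mid Y+\sqrt\eta W)-\mmse(U\mid Y)\le C\eta$ for all $\eta>0$.
\end{enumerate}
Then there is $v\in[0,1]$ such that, along a subsequence, $\sigma_n\to\sigma$ and $(X_a,\E[U\mid Y])$ converges in law to
\[
\Big((Z,\theta),\ \E\big[(Z,\mu(Z,\theta))\,\big|\,\Omega,\ \mu(Z,\theta)+\sigma w\big]\Big),
\]
where $Z=\Omega+\sqrt vN$ as in Definition \ref{def:pot}.
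\end{proposition}

The idea is as follows. Condition (C) makes the posterior mean a function of the Gaussian space $\G$. Section \ref{sec:obs} shows that derivatives along $\G$ of functions of the data are again functions of the data, apart from the effect of individual sites. This alone would still allow the data to reveal a Gaussian variable modulo a lattice. Section \ref{sec:cavity} uses the phase symmetry to exclude such behavior.

Section \ref{sec:iso} verifies (A)--(C) for typical masks and noise levels. Section \ref{sec:hj} turns the proposition into a differential equation and solves it. Section \ref{sec:general} removes the smoothness assumptions.

\subsubsection{Derivatives of observables}\label{sec:obs}
Assume (A). After dividing by $\sigma_n$ we write $Y=S(\xi)+w$, and $H=H_\xi\oplus H_w$. Let $\G_\xi$ be the closed span of the primitives that involve only $\xi$, and let $\G_w$ be its orthogonal complement in $\G$.

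A site of the limit space is a sequence $b=(b_n)$, and two sequences are identified if they agree along the ultrafilter. We write $X_b$ for $[X_{b_n}]$, and similarly for the other variables. Each chaos component of $z_a=\sum_jA_{aj}\varphi(\xi_j)$ has a block diagonal kernel with blocks of size $O(n^{-1/2})$, so it is flat. Hence the coordinates of $z_a$ lie in $\G_\xi$, and $z_a\sim\mathcal{CN}(0,1)$. By (A), the vectors $(X_b,w_b)$ at distinct sites are uncorrelated, and therefore independent. Let $\G^\circ$ be the orthogonal complement in $\G$ of the coordinates of all the $w_b$ and all the $\xi_j$. It contains the coordinates of every $X_a$.

An \emph{observable} is a variable $F=[G_n(Y)]$ with $\sup_n\E|(\nabla^kG_n)(Y)|^p<\infty$ for all $k,p$. Each derivative of $S$ has bounded operator norm as a map from tensors to vectors, so $G_n(Y)$ is a smooth sequence. Let $\Y$ be the $\sigma$-field generated by the observables. Put $F_b=[\partial G_n/\partial Y_b]=\partial F/\partial w_b$, and define
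\[
D_eF=\partial_eF-\sum_b\langle F_b,\partial_eY_b\rangle,\qquad e\in\G .
\]
This is the derivative of $F$ with the outputs of the individual sites held fixed. The sum converges by the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:obs}
Let $F$ be an observable.
\begin{enumerate}
\item[(i)] $\partial_eF$ is $\Y$-measurable for $e\in\G_w$.
\item[(ii)] $D_eF$ is $\Y$-measurable for $e\in\G^\circ$.
\item[(iii)] For each pixel $j$ we have $D_{\xi_j}F=\varphi'(\xi_j)^{\mathrm T}\beta_j$, where $\beta_j\in\R^2$ is $\Y$-measurable and $\E\sum_j|\beta_j|^2<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{Part (i):} Every coordinate of $\xi$ is observed linearly in noise. Let $E\subset H$ be spanned by these observations. Then $H=E\oplus H_w$, and the two oblique projections are bounded. It suffices to treat $e=[I_d(T)]$, where $T$ has no component in $H_\xi^{\otimes d}$. Applying projections slot by slot preserves flatness. So, up to reordering slots, $T$ is a finite sum of flat tensors $T'\in E^{\otimes j}\otimes H_w^{\otimes k}$ with $k\ge1$. By Lemma \ref{lem:chaos}(iv), $\partial_eF$ is the sum of the terms $[\langle I_j(T'),(\nabla^kG_n)(Y)\rangle]$. Each is an observable, because $I_j(T')$ is a polynomial in $Y$ of bounded degree and norm.

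\textit{A transport formula:} Let $V=V_n(\xi)\in H_w$ be bounded in every $L^p$. Suppose that
\begin{equation}\label{eq:var}
\Var\langle V,\nabla_w\zeta_n\rangle\to0\quad\text{for every primitive $\zeta=[\zeta_n]$ orthogonal to all the $w_b$.}
\end{equation}
Let $e'$ be the projection of $[\langle V,w\rangle]$ onto $\G^\circ\cap\G_w$. We claim that every smooth sequence $F_n$, with limit $F$, satisfies
\begin{equation}\label{eq:transport}
[\langle V,\nabla_wF_n\rangle]=\partial_{e'}F+\sum_b\Big\langle[V_b],\frac{\partial F}{\partial w_b}\Big\rangle .
\end{equation}
This is immediate if $F$ is a coordinate of some $w_b$. If $F=\zeta$ as in \eqref{eq:var}, the left side is the constant $\lim\E[\langle V,w\rangle\zeta_n]$. It equals $\E[e'\zeta]$, because $[\langle V,w\rangle]$ is orthogonal to $\G_\xi$. Both sides of \eqref{eq:transport} obey the Leibniz rule, and they are $L^1$-continuous for the first-order seminorm of Lemma \ref{lem:chaos}(ii). This proves the claim.

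\textit{Part (ii):} For $e\in\G^\circ\cap\G_w$ we have $D_e=\partial_e$, so (i) applies. Now let $e=[e_n]\in\G^\circ\cap\G_\xi$ have degree $d$. Put $u=\nabla e_n/d$ and $V=S'(\xi)u$. Lemma \ref{lem:chaos}(iv) with $k=1$ and the chain rule give
\[
\partial_eF=[\langle V,(\nabla G_n)(Y)\rangle],\qquad \partial_eY_b=[V_b].
\]
To check \eqref{eq:var}, put $q=\nabla_w\zeta_n$. Then
\[
|\nabla\langle V,q\rangle|\le C\Big(\|\nabla^2\zeta_n\|\,|u|+\|\nabla^2e_n\|\,|q|+|u|\max_b|q_b|+|q|\max_j|u_j|\Big).
\]
The third term comes from the second derivatives of the $\mu_b$. The fourth comes from those of $\varphi$ inside $\bm z=\bm{Ax}$. All four terms vanish in $L^2$ by Lemma \ref{lem:chaos}(v), so the Poincar\'e inequality gives \eqref{eq:var}. Now \eqref{eq:transport} reads $D_eF=\partial_{e'}F$, and (i) applies.

\textit{Part (iii):} Let $\beta_j$ be the limit of the gradient of $G_n(Y)$ with respect to $x_j$, taken through the detector outputs only. The formula for $D_{\xi_j}F$ is the chain rule, and square summability follows from $\|\bm A\|=\sqrt\delta$. Each coordinate of $\beta_j$ has the form $[\langle V,(\nabla G_n)(Y)\rangle]$, where $V_a$ is the derivative of $\mu_a(X_a)$ in the $z$-direction $A_{aj}$ or $\ii A_{aj}$. Here $[V_b]=0$ for all $b$, and
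\[
|\nabla\langle V,q\rangle|\le C\big(\|\nabla^2\zeta_n\|+\max_b|q_b|\big).
\]
So \eqref{eq:transport} and (i) apply again.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:cavity}}\label{sec:cavity}
Add $W$ to the Gaussian space and count $W_b$ as part of the noise at site $b$. Thus $\G^\circ$ is now also orthogonal to the $W_b$. Let $Y^\eta=Y+\sqrt\eta W$. Denote by $\Y$, $\Y^\eta$ and $\Y^+$ the $\sigma$-fields generated by the observables of $Y$, $Y^\eta$ and $(Y,W)$. Lemma \ref{lem:obs} applies to all three. For the first two, replace $e$ by its projection onto the primitives of the smaller Gaussian space, which does not change the derivative. Put
\[
\hat U=\big[\E[U\mid Y]\big],\qquad \hat z=\big[\E[z_a\mid Y]\big],\qquad \rho=z_a-\hat z .
\]
Then $\E[\rho\mid\Y^+]=0$.

\medskip\noindent\textit{Step 1: Regularity of the posterior mean.}
Let $U^\eta=\E[U\mid Y^\eta]$ and $G^\eta(Y)=\E[U^\eta\mid Y]$. By (C), both are within $C\sqrt\eta$ of $\E[U\mid Y]$ in $L^2$. Bessel's inequality for the Hermite expansion in $W$ gives
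\[
|\nabla^kG^\eta|^2\le k!\,\eta^{-k}\,\Var(U^\eta\mid Y),\qquad k\ge1 .
\]
So $[G^\eta(Y)]$ is an observable, and $\E|\nabla G^\eta|^2\le C$ uniformly in $\eta$. Let $\eta\to0$. By Lemma \ref{lem:chaos}(iii) and weak compactness, $\hat U$ has a square integrable gradient, which is a weak limit of gradients of observables. Hence $\E|\nabla\rho|^2<\infty$. Moreover, by Lemma \ref{lem:obs}, $\partial_e\rho$ is $\Y$-measurable whenever $e\in\G$ is orthogonal to all the $X_b$.

The same construction, with $Y^\eta$ in place of $Y$, shows that $\hat U$ is an $L^2$ limit of observables of $Y^\eta$ as $\eta\to0$.

\medskip\noindent\textit{Step 2: The conditional covariances of $\rho$.}
Let $e$ be orthogonal to all the $X_b$, and let $G$ be a bounded observable of $(Y,W)$. Gaussian integration by parts gives
\[
\E[\rho eG]=\E[G\,\partial_e\rho]+\E[\rho\,\partial_eG].
\]
The last term is zero, because $\partial_eG$ is $\Y^+$-measurable. Therefore $\E[\rho e\mid\Y^+]=\partial_e\rho$.

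Next let $h$ be a finite linear combination of coordinates of the $x_j$ and of the detector variables $X_{a'}$, with a coefficient vector of unit norm. Both $\bm x$ and $\theta$ are observed linearly in noise. So $h$ is an observable minus some $e_h\in\G_w$ with $\E e_h^2\le C$, and $\E[\rho h\mid\Y^+]=-\partial_{e_h}\rho$.

It follows that the relations
\[
\langle c^\circ,e\rangle=\E[\rho e\mid\Y^+]\quad(e\in\G^\circ),\qquad c_j=\E\big[\rho\,(\operatorname{Re}x_j,\operatorname{Im}x_j)\mid\Y^+\big]
\]
define a $\Y$-measurable, square integrable random vector $c=(c^\circ,(c_j)_j)$. It takes values in the complexification of $\G^\circ\oplus\ell^2$, to which we extend the inner product bilinearly.

\medskip\noindent\textit{Step 3: The phase symmetry.}
Multiply all the $\xi_j$ and all complex noise coordinates by $e^{\ii\alpha}$. This preserves the Gaussian measure and rotates each $Y_b$, so it maps observables to observables. It multiplies $\rho$ by $e^{\ii\alpha}$. On primitives of degree $d$ it acts with frequencies of modulus at most $d$.

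Let $\mathsf R$ be the antisymmetric generator of this action on $\G$, and let $\mathcal R$ be its generator on $L^2(\sigma(\G))$. Let $\mathsf M$ be the operator that multiplies a Wick product of eigenvectors of $\mathsf R$ by the sum of the moduli of their frequencies. It commutes with $\mathsf N$, and $0\le\mathsf M\le\mathsf N$.

Let $F$ be an observable of $Y^\eta$. Split the countably many coordinates on which it depends into orthogonal, finite-dimensional invariant blocks. We use one block $(X_b,w_b,W_b)$ for each relevant site, and blocks of dimension at most two for the rest. Let $\mathcal R_K$ generate the rotation of the first $K$ blocks. These operators are simultaneously diagonal with $\mathsf M$ and dominated by it. Since $\mathsf MF\in L^2$, we get $\mathcal R_KF\to\mathcal RF$ in $L^2$, and $\E|\mathsf R\nabla F|^2\le\E|\mathsf MF|^2<\infty$.

By the chain rule, Lemma \ref{lem:obs}(iii) and the identity $\varphi'(\xi_j)(\ii\xi_j)=\ii x_j$,
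\begin{equation}\label{eq:rot}
\mathcal R_KF=\sum_{e}(\mathsf Re)\,D_eF+\sum_j\langle\ii x_j,\beta_j\rangle+\sum_b\langle F_b,\mathcal RY^\eta_b\rangle .
\end{equation}
The sums are restricted to the first $K$ blocks, and $e$ runs over an orthonormal basis of their part in $\G^\circ$. Both $\mathcal RF$ and the last sum are $\Y^+$-measurable, since $\mathcal RY_b^\eta$ is linear in $Y_b^\eta$. Multiply \eqref{eq:rot} by $\rho$, condition on $\Y^+$ and let $K\to\infty$. We obtain
\begin{equation}\label{eq:orth}
\langle c,Q\rangle=0\quad\text{almost surely},\qquad Q=\big(\mathsf RD^\circ F,\ (-\ii\beta_j)_j\big),
\end{equation}
where $D^\circ F\in\G^\circ$ represents $e\mapsto D_eF$, and $-\ii\beta_j\in\R^2$ is $\beta_j$ rotated by a right angle. The vector $Q$ is square integrable, because $D^\circ F$ differs from the projection of $\nabla F$ only along the $X_{a'}$, where $\mathsf R$ is bounded. By Lemma \ref{lem:obs}, $Q$ is $\Y^\eta$-measurable.

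\medskip\noindent\textit{Step 4: Replacing $c$ by its mean.}
Any two events of positive probability, one in $\Y$ and one in $\Y^\eta$, intersect with positive probability. To see this, note that such events agree up to null sets with ultraproducts of events $\{Y\in B_1\}$ and $\{Y^\eta\in B_2\}$. Suppose both have probability at least $p$. The function
\[
k(Y)=\Phi^{-1}\big(\Prob(Y^\eta\in B_2\mid Y)\big)
\]
is $\eta^{-1/2}$-Lipschitz by the Neyman--Pearson lemma. It is therefore a Lipschitz function of $(\xi,w)$. Since $\E\Phi(k)\ge p$, Gaussian concentration gives $\Prob(k<-C)\le p/2$ for some $C=C(p,\eta)$. So the intersection has probability at least $\Phi(-C)p/2$, uniformly in $n$.

Consequently the support of $(c,Q)$ is the product of the two supports. By \eqref{eq:orth} these supports are orthogonal, so $\langle\E c,Q\rangle=0$ almost surely.

We now compute $\E c$. Multiplying the $\xi_j$ by a character $\chi(j)$ of the group rotates the pixel outputs and permutes the detectors within each pattern. So the expected posterior covariance of $\bm x$ is a diagonal matrix $\operatorname{diag}(\epsilon_j)$, with $0\le\epsilon_j\le1$, and
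\begin{equation}\label{eq:diag}
\bm\Sigma=\bm A\operatorname{diag}(\epsilon_j)\bm A^\UH .
\end{equation}
In particular $\E[\rho\bar x_j]=\lim A_{aj}\epsilon_j=0$. Also $\E[\rho x_j]=0$ by phase symmetry. Hence $\E c=(r,0)$, where $r$ is the orthogonal projection of $\rho$ onto the complexification of $\G^\circ$. This projection commutes with rotations, so $\mathsf Rr=\ii r$. Since $\mathsf R$ is antisymmetric, $\langle r,\mathsf RD^\circ F\rangle=0$ becomes
\begin{equation}\label{eq:inv}
D_{\operatorname{Re}r}F=D_{\operatorname{Im}r}F=0\qquad\text{for every observable $F$ of $Y^\eta$.}
\end{equation}

\medskip\noindent\textit{Step 5: The cavity field.}
Let $\varepsilon=\lim\Sigma_{aa}=\E[r\bar z_a]$. Put $r'=\varepsilon r/\E|r|^2$, with $r'=0$ if $\varepsilon=0$, and let $\omega=z_a-r'$. Then $r'$ and $\omega$ are independent circular Gaussian variables. Call their variances $v$ and $1-v$. For another detector $a'$, condition (B) gives $\E[r\bar z_{a'}]=\lim\Sigma_{aa'}=0$. Together with phase symmetry, this shows that $r'$ is independent of $\theta_a$ and of every $X_b$ with $b\ne a$.

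Let $\Xi$ denote the Gaussian coordinates orthogonal to $(r',\theta_a,w_a)$; they include $\omega$. For fixed $\Xi$, change variables from $(r',\theta_a,w_a)$ to $(r',\theta_a,Y_a)$. An observable $F$ of $Y^\eta$ becomes a locally Sobolev function of finitely many variables. Its derivatives in $r'$ vanish by \eqref{eq:inv}. Its derivatives in $\theta_a$ vanish because $\theta_a$ enters the data only through $Y_a$. Thus $F$ is $\sigma(\Xi,Y_a)$-measurable. By Step 1, so is $\hat U$.

Given $(\Xi,Y_a)$, the law of $X_a$ is the posterior of the scalar channel with prior $z_a\sim\mathcal{CN}(\omega,v)$ and output $Y_a$. Let $\mathcal O=\sigma(Y_a,\hat U)\subset\sigma(\Xi,Y_a)$. It is generated by limits of functions of $Y$, so $\hat U=\E[U\mid\mathcal O]$.

It remains to show that $\omega$ is $\mathcal O$-measurable, for then $\hat U=\E[U\mid\omega,Y_a]$. If $\varepsilon=0$, then $\omega=z_a=\hat z$. Otherwise let $\psi(\omega,Y_a)=\E[z_a\mid\Xi,Y_a]$. The Jacobian of $\psi$ in $\omega$ is $2/v$ times a positive definite covariance matrix, so $\psi$ is strictly monotone in $\omega$. Let $\omega'$ be a conditionally independent copy of $\omega$ given $\mathcal O$. Since $\hat z=\E[\psi(\omega,Y_a)\mid\mathcal O]$,
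\[
0=\operatorname{Re}\E[r\bar\omega]=\operatorname{Re}\E[\rho\bar\omega]
=\tfrac12\operatorname{Re}\E\Big[\big(\psi(\omega,Y_a)-\psi(\omega',Y_a)\big)\overline{(\omega-\omega')}\Big].
\]
Hence $\omega=\omega'$ almost surely, and $\omega$ is $\mathcal O$-measurable. \qed

\subsubsection{Typical masks and noise levels}\label{sec:iso}
The off-diagonal entries of $\bm{AA}^\UH$ are either zero or averages of $n$ independent, centered, bounded variables. So (A) holds in probability by Hoeffding's inequality. The next lemma gives (B).

\begin{lemma}\label{lem:iso}
In a regular model with random masks, $\int_1^2\E\max_{a\ne a'}|\Sigma_{aa'}|\,\mathrm d\sigma^2\to0$.
\end{lemma}
\begin{proof}
Let $a$ and $a'$ belong to patterns $l$ and $l'$. By \eqref{eq:diag},
\[
\Sigma_{aa'}=\frac1n\sum_jD_{l,j}\bar D_{l',j}\chi(j)\,\epsilon_j
\]
for a character $\chi$. In particular, every diagonal entry equals $\bar\epsilon=\frac1n\sum_j\epsilon_j$.

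For $a\ne a'$ we have $\E\Sigma_{aa'}=0$. If $l\ne l'$, multiply the $l$-th mask by a constant phase different from $1$; this preserves its law and every $\epsilon_j$. If $l=l'$, then $\chi$ is nontrivial, and $\E\epsilon_j$ does not depend on $j$ by translation invariance.

Let $h_j$ be the real or imaginary part of $D_{l,j}\bar D_{l',j}\chi(j)$. There are at most $2\delta^2n$ such vectors $h$. Let $\mathsf i(\eta)$ be $\frac1nI(\xi;Y)$ when $t$ is replaced by $t(1+\eta h_j)$ at pixel $j$. By \eqref{eq:immse},
\[
\mathsf i'(\eta)=\frac{t}{n\sigma^2}\sum_jh_j\epsilon_j(\eta).
\]
For $0\le\eta\le\eta_0\le\frac12$, the error $\epsilon_j(\eta)$ lies between the unperturbed errors at noise variances $\sigma^2/(1+\eta_0)$ and $\sigma^2/(1-\eta_0)$. Therefore
\begin{equation}\label{eq:sand}
\Big|\frac1n\sum_jh_j\epsilon_j-\frac{\sigma^2}t\cdot\frac{\mathsf i(\eta_0)-\mathsf i(0)}{\eta_0}\Big|
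\le\bar\epsilon\Big(\frac{\sigma^2}{1-\eta_0}\Big)-\bar\epsilon\Big(\frac{\sigma^2}{1+\eta_0}\Big).
\end{equation}
The right side does not depend on $h$. Its integral over $\sigma^2\in[1,2]$ is $O(\eta_0)$, because $\bar\epsilon$ is monotone and bounded.

By Lemma \ref{lem:cont}, changing $k$ mask entries changes $\mathsf i(0)$ and $\mathsf i(\eta_0)$ by at most $C\sqrt{k/n}$. Concentration for the Hamming distance shows that each deviates from its mean by a fixed amount with probability at most $Ce^{-cn}$. A union bound over $h$, together with \eqref{eq:sand} and $\E\Sigma_{aa'}=0$, bounds the upper limit in the lemma by $C\eta_0$. Let $\eta_0\to0$.
\end{proof}

\begin{lemma}\label{lem:grad}
Suppose that $g$ depends smoothly on a parameter $p$, with $\nabla_pg$ bounded. Put
\[
\mathsf f_n(p)=\tfrac1mI(\xi;Y),\qquad \Psi^{\rm reg}(p,v)=I\big(Z,\theta;\mu(Z,\theta)+\sigma w\mid\Omega\big).
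\]
There are $v_n=v_n(p,\sigma,\bm A)\in[0,1]$ such that, for every $p$,
\[
\int_1^2\E\big|\nabla_p\mathsf f_n(p)-(\nabla_p\Psi^{\rm reg})(p,v_n)\big|\,\mathrm d\sigma^2\to0 .
\]
\end{lemma}
\begin{proof}
The MMSE of $Z$ in the scalar channel is continuous in $(v,\sigma)$, and it is strictly increasing in $v$ by \eqref{eq:second}. Let $v_n$ be the value at which it is closest to $\bar\epsilon$.

By \eqref{eq:immse}, $\nabla_p\mathsf f_n$ is the average over $a$ of the bounded quantities
\[
\sigma^{-2}\,\E\big\langle\mu(X_a)-\E[\mu(X_a)\mid Y],\ \nabla_p\mu(X_a)\big\rangle .
\]
The same formula in the scalar channel gives $\nabla_p\Psi^{\rm reg}$. For each $a$, the MMSE of $U$ is a bounded nondecreasing function of $\sigma^2$. By the maximal inequality for monotone functions, (C) fails with constant $C$ only on a set of $\sigma^2$ of measure $O(1/C)$.

Suppose the lemma is false. Using Lemma \ref{lem:iso}, we can then choose masks, noise levels and detectors along a subsequence so that (A)--(C) hold, while the displayed quantity stays away from $\nabla_p\Psi^{\rm reg}(p,v_n)$. By Proposition \ref{prop:cavity}, along a further subsequence it converges to $\nabla_p\Psi^{\rm reg}(p,v)$. Also $\bar\epsilon=\Sigma_{aa}$ converges to the scalar MMSE at $v$, so $v_n\to v$. This is a contradiction.
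\end{proof}

\subsubsection{The interpolation}\label{sec:hj}
In this section we prove Theorem \ref{thm:main} when $t>0$, $x_j=\varphi(\xi_j)$ as in Definition \ref{def:reg}, and $f$ is smooth with compact support in $(0,\infty)\times\R$.

Give each detector an independent, known Bernoulli label with mean $s$. Detectors with label $1$ report $y_a$. The others report $\sqrt\lambda z_a+\mathcal{CN}(0,1)$. Let $mJ_n(s,\lambda)$ be the information about $\bm x$ in these reports and $\bm y^t$. The functions $J_n$ are concave in $\lambda$, and they are uniformly Lipschitz on $[0,1]\times[0,\Lambda]$ for each $\Lambda$. Since $\bm A^\UH\bm A=\delta\bm I$,
\begin{equation}\label{eq:ends}
J_n(0,\lambda)=L(\lambda):=\frac{\iota(t+\delta\lambda)}\delta,\qquad J_n(1,\lambda)=\frac{I_n(t)}\delta,\qquad \partial_\lambda J_n\le(1-s)L'(0).
\end{equation}
The last bound holds because $\mmse(z_a\mid\bm y^t)=\Ex(t)$.

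Suppose that $I_n(t)$ does not converge to $\mathcal I(t)$ in probability. We first produce a limit $J$ of the $J_n$ that has the wrong value at $s=1$ and satisfies a differential equation. We then show that the equation forces the right value.

\medskip\noindent\textit{Step 1: The equation.}
Let $\vartheta$ be a smooth step function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\theta=(\theta^1,\theta^2)$ put $B=\vartheta\big((s-\Phi(\theta^2))/\kappa\big)$. Consider the regular model with parameter $p=(s,\lambda)$ and
\[
g(z,\theta)=\Big(MB,\ \ Bf(|z|,\theta^1),\ \ \sqrt{2\lambda}\,(1-B)\,z\,\vartheta(M-|z|)\Big).
\]
Let $k(s)=-s\log s-(1-s)\log(1-s)+sI(\theta^1;y\mid Z)$. This term accounts for the information about the labels and about $\theta^1$. Let
\[
\Psi^{\rm mix}(s,\lambda,v)=s\Psi(v)+(1-s)\log(1+\lambda v).
\]
Fix $\epsilon>0$ and a compact rectangle in $(0,1)\times(0,\infty)$. Choose $M$ large, then $\kappa$ small, then $\tau$ small. We claim that on the rectangle, for $\sigma^2\in[1,1+\tau]$, all $v$, all masks and large $n$,
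\begin{equation}\label{eq:approx}
|\mathsf f_n-k-J_n|\le\epsilon,\qquad \big|\nabla_p(\Psi^{\rm reg}-k-\Psi^{\rm mix})\big|\le\epsilon .
\end{equation}

Indeed, Lemma \ref{lem:cont} lets us set $\tau=0$ and $\sigma=1$, replace $B$ by the label $1\{\Phi(\theta^2)<s\}$, and remove the cutoff on $z$. The conditional entropy of a label given the first output tends to zero as $M\to\infty$. Also $I(\theta^1_a;y_a\mid z_a)\to I(\theta^1;y\mid Z)$ by the central limit theorem. This proves the first bound. In the same way, $\Psi^{\rm reg}$ is uniformly close to $k+\Psi^{\rm mix}$.

At $\tau=0$ and $\sigma=1$, the function $\Psi^{\rm reg}$ is concave in $\lambda$. It is also concave in $s\in[\kappa,1]$, because the law of $B$ is affine in $s$ and entropy is concave. So uniform closeness on a slightly larger rectangle implies closeness of the partial derivatives. By \eqref{eq:immse}, these derivatives are continuous in $(\tau,\sigma)$, uniformly in the other variables. This proves \eqref{eq:approx}.

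Let $\epsilon\to0$ and let the rectangles exhaust the domain. By Lemma \ref{lem:grad}, the Arzel\`a--Ascoli theorem and a diagonal argument, we can choose dimensions, masks and regular models such that
\begin{itemize}
\item[--] $J_n\to J$ and $\mathsf f_n-k\to J$ locally uniformly, with $J(1,\cdot)\ne\mathcal I(t)/\delta$;
\item[--] $\nabla_p(\mathsf f_n-k)-(\nabla_p\Psi^{\rm mix})(p,v_n)\to0$ in $L^1_{\rm loc}$.
\end{itemize}
Concavity in $\lambda$ gives $\partial_\lambda\mathsf f_n\to\partial_\lambda J$ almost everywhere. Since $v/(1+\lambda v)$ is strictly increasing in $v$, the $v_n$ converge locally in measure to some $v(s,\lambda)\in[0,1]$. Hence, for almost every $(s,\lambda)$,
\begin{equation}\label{eq:hj}
\partial_sJ=\Psi(v)-\log(1+\lambda v),\qquad \partial_\lambda J=\frac{(1-s)v}{1+\lambda v}.
\end{equation}
The function $J$ also inherits \eqref{eq:ends}. Call its constant value at $s=1$ simply $J(1)$.

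\medskip\noindent\textit{Step 2: The upper bound.}
Integrate \eqref{eq:hj} in $s$. For almost every $\lambda$, and then for every $\lambda$ by continuity,
\[
J(1)\le L(\lambda)+\max_{v\in[0,1]}\big[\Psi(v)-\log(1+\lambda v)\big].
\]
At the point $\lambda_*$ of Lemma \ref{lem:pot}(iii), the right side equals $\mathcal I(t)/\delta$.

\medskip\noindent\textit{Step 3: The lower bound.}
Fix $\Lambda>\sup\ell$ and put $\Gamma(s,\lambda)=J(s,\lambda)-(1-s)L(\lambda)$. Then $\Gamma(0,\cdot)=0$, $\Gamma(1,\cdot)=J(1)$, and
\[
\partial_s\Gamma=L(\lambda)+\Psi(v)-\log(1+\lambda v).
\]
Fix $s<1$ for which \eqref{eq:hj} holds at almost every $\lambda$. Let $\lambda_0$ minimize $\Gamma(s,\cdot)$ over $[0,\Lambda]$. We claim that, along such $\lambda\in[0,\Lambda]$,
\begin{equation}\label{eq:contact}
\liminf_{\lambda\to\lambda_0}\partial_s\Gamma(s,\lambda)\ge P_t(\lambda_0)/\delta\ge\mathcal I(t)/\delta .
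\end{equation}
There are three cases.
\begin{enumerate}
\item[(a)] If $0<\lambda_0<\Lambda$, the concave function $J(s,\cdot)$ is touched from below at $\lambda_0$ by a differentiable function. So $\partial_\lambda J\to(1-s)L'(\lambda_0)$ as $\lambda\to\lambda_0$. By \eqref{eq:hj}, this says that $v\to v_t(\lambda_0)$.
\item[(b)] If $\lambda_0=0$, the same conclusion follows from minimality and the last bound in \eqref{eq:ends}.
\item[(c)] If $\lambda_0=\Lambda$, minimality gives $\limsup v\le v_t(\Lambda)$. This suffices, because $\Psi(v)-\log(1+\Lambda v)$ is decreasing in $v$.
\end{enumerate}
Now let
\[
u_\beta(s)=-\frac1\beta\log\int_0^\Lambda e^{-\beta\Gamma(s,\lambda)}\,\mathrm d\lambda .
\]
Then $J(1)=\int_0^1u_\beta'(s)\,\mathrm ds$. The derivative $u_\beta'(s)$ is the average of the bounded function $\partial_s\Gamma$ under a measure that concentrates on the minimizers of $\Gamma(s,\cdot)$ as $\beta\to\infty$. By \eqref{eq:contact} and Fatou's lemma, $J(1)\ge\mathcal I(t)/\delta$.

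Steps 2 and 3 contradict $J(1)\ne\mathcal I(t)/\delta$. So $I_n(t)\to\mathcal I(t)$ in probability.

\subsubsection{General priors and channels}\label{sec:general}
First keep $f$ smooth and compactly supported. A variable with law $p_X$ can be written as $\varrho(|\xi_j|)\xi_j/|\xi_j|$. Approximate $\varrho$ in $L^2$ by smooth functions with compact support in $(0,\infty)$, normalized to give unit variance. By Lemma \ref{lem:cont}, $I_n(t)$ changes little, uniformly in $n$ and the masks. The function $\iota$ converges locally uniformly, and so does $\Ex$ by concavity. Hence $P_t$ converges uniformly on $[0,\Lambda]$, where its infimum is attained. The same argument lets $t$ tend to zero.

Finally, approximate a general $f$ by smooth compactly supported functions $\tilde f$, so that $d=\E|(f-\tilde f)(|Z|,\theta)|^2$ is small. For every choice of masks, $z_a$ has the law of $n^{-1/2}\sum_jx_j$. The central limit theorem and the assumptions on $f$ and $p_X$ therefore give $\E|(f-\tilde f)(|z_a|,\theta_a)|^2\to d$. Apply Lemma \ref{lem:cont} to each term of
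\[
I(\bm x;\bm y,\bm y^t)=I(\bm x,\bm\theta;\bm y,\bm y^t)-\sum_aI(\theta_a;y_a\mid z_a).
\]
For large $n$, this shows that $I_n(t)$ changes by $O(\sqrt d)$. Likewise $\Psi(v)$ changes by $O(\sqrt d)$, uniformly in $v$. This proves convergence in probability. The variables $I_n(t)$ are uniformly bounded, so they also converge in $L^1$. \qed

\subsection{Proof of Theorem \ref{thm:mmse}}
Since $\Ex(t+\delta\lambda)\le1/(\delta\lambda)$, we have $1+\lambda v_t(\lambda)\le\delta/(\delta-1)$. Also $\iota(\gamma)\to\infty$, because $X$ has a uniform phase when it is nonzero. So $P_t(\lambda)\to\infty$ as $\lambda\to\infty$, uniformly in $t$. The minimizers thus form a nonempty compact set.

By Lemma \ref{lem:pot}(ii), $\partial_\lambda v<0$, so $\Delta=0$ at every positive minimizer. If $\lambda=0$ is a minimizer, then $\Delta\le0$ there, while $\Delta=\Psi'\ge0$. Hence $\partial_tP_t=\Ex(t+\delta\lambda)$ at all minimizers.

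By Danskin's theorem, the right derivative of $\mathcal I$ is $\varepsilon_t$. Moreover, $\mathcal I$ is differentiable at $t>0$ exactly when the minimizer is unique. The functions $\E I_n$ are concave with derivative $\mathrm{MMSE}_n$, and they converge to $\mathcal I$. Parts (i) and (ii) follow from the convergence of derivatives of concave functions.

For (iii), let $\bm m_t$ and $\bm C_t$ be the posterior mean and covariance of $\bm x$ given $(\bm y,\bm y^t)$. By \eqref{eq:second}, for each $t>0$ there is $t'\le t$ with $\E|\bm C_{t'}|^2\le n/t$. Therefore
\[
\E|\hat{\bm x}^\UH\bm x|^2\le\E|\bm m_{t'}|^2+\E\|\bm C_{t'}\|\le n\big(1-\mathrm{MMSE}_n(t)\big)+\sqrt{n/t}.
\]
Divide by $n$ and apply (ii). \qed

\subsection{Proof of Theorem \ref{thm:two}}
Here $v=v_0(\lambda)=1/(1+\lambda)$. By Lemma \ref{lem:pot}(ii), $P_0$ is strictly increasing provided $\ell(v)<\lambda$ for all $\lambda>0$. This condition is equivalent to
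\begin{equation}\label{eq:two}
\Ez(v)>\frac v2\Big(1+\frac1{1+2\lambda}\Big).
\end{equation}
It suffices to prove \eqref{eq:two} when $|Z|$ itself is observed.

Condition on $\Omega$ and rotate it onto the positive axis. Let $u=|\Omega|^2/v$ and $\nu=\sqrt{2u}$. Then $\sqrt{2/v}\,Z=\nu+\alpha+\ii\beta$, with independent standard normal $\alpha$ and $\beta$. By symmetry, the error in estimating $\beta$ is $1$. To bound the error for $\alpha$, put $k(\alpha)=1-\nu\alpha/(2+\nu^2)$ and
\[
T=(\alpha k-k')+(1-\beta^2)(k'+\nu k).
\]
The vector field $\mathcal L=(\nu+\alpha)\partial_\beta-\beta\partial_\alpha$ annihilates functions of $|Z|$. Its Gaussian adjoint is $\mathcal L^*=-\mathcal L+\nu\beta$, and $T=\mathcal L^*(-\beta k)$. So $\E[T\mid |Z|]=0$. A direct computation gives
\[
\E[\alpha T]=1,\qquad \E T^2=1+2\nu^2-\frac{2\nu^2}{2+\nu^2}=\frac{1+3u+4u^2}{1+u}.
\]
By the Cauchy--Schwarz inequality, for $u>0$,
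\[
\mmse(\alpha\mid|Z|)\ge\frac{1+u}{1+3u+4u^2}>\frac1{1+2u+2u^2}>e^{-2u}.
\]
The variable $u$ is exponential with mean $\lambda$, so $\E e^{-2u}=1/(1+2\lambda)$. This proves \eqref{eq:two}. Hence $\lambda_0=0$ and $\varepsilon_0=1$. The statement about estimators follows from Theorem \ref{thm:mmse}(iii). \qed

\subsection{Proof of Theorem \ref{thm:noise}}
For the Gaussian prior at $t=0$ we have $1/v=1+(\delta-1)\lambda$. In terms of $v\in(0,1]$,
\[
\Ex=\frac{(\delta-1)v}{\delta-v},\qquad P_0=-\log v+\delta\Psi(v)-(\delta-1)\log\frac{\delta-v}{\delta-1}.
\]
Put $v=\sigma^2u$. As $\sigma\to0$, the variable $(|Z|-|\Omega|)/\sigma$ approaches $\sqrt u\operatorname{Re}(N\bar\Omega/|\Omega|)$ in $L^2$, locally uniformly in $u$. Applying Lemma \ref{lem:cont} conditionally on $\Omega$ gives $\Psi(\sigma^2u)\to\frac12\log(1+u/2)$. So, up to an additive constant, $P_0+\log\sigma^2$ converges locally uniformly to
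\[
-\log u+\frac\delta2\log\Big(1+\frac u2\Big).
\]
The unique minimizer of this function is $u=4/(\delta-2)$.

The conditional density of $|Z|$ given $\Omega$ is at most $C/\sqrt v$. The entropy power inequality then gives $\Psi(\sigma^2u)\ge\frac12\log(1+cu)$ for all $\sigma$. Since $\delta>2$, the minimizers in $u$ stay in a compact subset of $(0,\infty)$. They therefore converge to $4/(\delta-2)$, and
\[
\frac{\varepsilon_0}{\sigma^2}\longrightarrow\frac{\delta-1}\delta\cdot\frac4{\delta-2}.
\]
This completes the proof. \qed

\end{document}
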